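\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\Le}{{\mathcal L}}
\newcommand{\Nc}{{\mathcal N}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Tc}{{\mathcal T}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\im}{{\rm i}}
\newcommand{\norma}[1]{\left\|#1\right\|}
\numberwithin{equation}{section}

\begin{document}

\title{Orbitally stable ground states of NLS\\ which are not asymptotically stable}
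\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that orbital stability of a ground state does not imply asymptotic
stability for the translation invariant NLS in space dimension 3. We
construct a $C^\infty$ nonlinearity with a nondegenerate branch of ground
states of strictly increasing mass, one of which is a limit of exponentially
localized breathers. For every $k$ we also construct $C^k$ examples in which
the derivative of the mass is positive. These are arbitrarily small
perturbations of the saturable nonlinearity. The proof treats the
nonlinearity as an unknown. Its values near the height of the soliton are
used to cancel the radiation in all harmonics at once, through an Abel
equation and a Nash--Moser scheme of high order.
\end{abstract}

\section{Introduction}

This paper concerns the relation between orbital and asymptotic stability
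for the ground states $e^{\im\omega t}Q_\omega$ of
\begin{equation}
\label{NLS}
\psi_t=\im\Delta\psi+\im g(|\psi|^2)\psi\ ,\qquad x\in\R^3\ ,\qquad g(0)=0\ .
\end{equation}
On a nondegenerate branch, orbital stability holds when the mass
$\norma{Q_\omega}_{L^2}^2$ increases with $\omega$
\cite{Wei86,GSS87,Mae12}. The study of asymptotic stability for translation
invariant equations began with \cite{BP92,Cuc01}. When the linearized
equation has internal modes, these can only decay by nonlinear coupling to
radiation, as described by the Fermi Golden Rule \cite{Sig93,SW99}. Bambusi
\cite{Bam13} and Cuccagna \cite{Cuc14} proved that an orbitally stable
ground state of \eqref{NLS} with any number of internal modes is
asymptotically stable, under further hypotheses which include this rule
(see also \cite{CM21}). Such hypotheses are believed to be generic
\cite{CM20}, but they are very hard to check, and one would like to know
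whether the implication holds without them.

The classical obstructions come from exactly solvable situations. The
soliton of the cubic equation on the line is a limit of two-soliton bound
states \cite{SY74}. The logarithmic equation, whose nonlinearity is singular
at zero, has pulsating Gaussians \cite{BM76}. Neither mechanism is available
for \eqref{NLS} with smooth $g$.

Here we prove that the implication is nevertheless false. There is a
$C^\infty$ function $g$, in the class considered in \cite{Bam13}, with an
orbitally stable ground state every neighborhood of which contains solutions
that oscillate forever and emit no radiation.

\vskip10pt
We now describe the proof. We look for solutions
$e^{\im\omega t}u(\lambda t,|x|)$, with $u$ periodic in its first argument
$\theta$, bifurcating from an internal mode with small amplitude $a$. Each
harmonic with $n\lambda>\omega$ radiates, so there are infinitely many
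conditions to fulfill. To meet them we modify $g$ in an interval of length
$O(a)$ around $Q_\omega(0)^2$. A modification $\gamma$ acts essentially as a
point source at the origin, whose strength at time $\theta$ is the
fractional integral $I^{3/2}\gamma$ evaluated at $|u(\theta,0)|^2$. This
last quantity is monotone on each half period. Hence the strength can be any
even function of $\theta$, which is the freedom needed for time reversible
solutions.

The main difficulty comes from the saddle point of $|u|^2$ at the instant
when $|u(\theta,0)|$ is minimal. There, a source of frequency $\mu$ in
$\theta$ requires a function $\gamma$ of frequency $\mu^2$. The inverse of
the linearized operator thus loses half of the derivatives, which is too
much for the usual Nash--Moser argument. We show that the additional
oscillations are transversal to a curve, and do not feed back into the
source. We can then perform many Newton steps with a frozen linear operator
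while paying for the loss only once.

The construction needs a slow internal mode, and these are found near the
critical points of the mass. Finally, a solution does not see the values of
$g$ above its own maximum. So we can insert infinitely many breathers, one
after the other, at increasing heights.

\vskip5pt
We now discuss the relation with earlier work. The slow mode near a critical
point of the mass appears in \cite{CP03}. The resulting oscillations were
observed numerically in \cite{MRS10}, and proved to last for long finite
times in \cite{CM18}. Breathers are discussed in \cite{Tao07} as a possible
obstruction to soliton resolution, and are excluded in several regimes in
\cite{AC24}. A different obstruction, in which the profile of a soliton
changes shape, is studied in \cite{CHS26}. The radiation was regarded as a
function of the nonlinearity in \cite{Den93,BMW94}, in order to prove
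rigidity of the sine-Gordon breathers. Among our tools, the use of
counterterms goes back to Moser \cite{Mos67}, and the extension of functions
by Chebyshev polynomials to Mityagin \cite{Mit61}. We also borrow the ideas
of conormal regularity and of Hadamard's parametrix.

\vskip5pt
The paper is organized as follows. The results are stated in
sect.~\ref{s.state}. In sect.~\ref{s.frame} we formulate the construction of
one breather, which is carried out in sects.~\ref{s.lin} and \ref{s.iter}.
In sect.~\ref{s.nls} we deduce the main theorems. Appendix~\ref{a.par}
contains the parametrix and Appendix~\ref{a.sat} treats the saturable
nonlinearity.

\section{Failure of asymptotic stability in NLS}\label{s.state}

Unless otherwise stated, a nonlinearity is a real function
$g\in C^\infty([0,\infty))$ with $g(0)=0$ and
$|g^{(k)}(s)|\le C_k\langle s\rangle^{p-k}$ for some $p<2/3$. Then
\eqref{NLS} is globally well posed in $H^1$. A ground state is a positive
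radial $H^1$ solution of
\begin{equation}
\label{gs}
-\Delta Q+\omega Q-g(Q^2)Q=0\ ,\qquad \omega>0\ .
\end{equation}
It decays exponentially, and $Q'(r)<0$ for $r>0$ \cite{GNN81}. Moreover
$Q''(0)<0$, since otherwise $Q$ would be constant. Put
$$
L_-:=-\Delta+\omega-g(Q^2)\ ,\qquad L_+:=L_--2g'(Q^2)Q^2\ .
$$
We speak of a \emph{regular branch} when the following holds.
\begin{itemize}
\item[(H1)] There is a $C^1$ family of ground states $Q_\omega$, with
$\omega$ in a compact interval $\I$.
\item[(H2)] On radial functions, $L_+$ has exactly one negative eigenvalue
and trivial kernel.
\end{itemize}
Then the full kernel of $L_+$ is spanned by the $\partial_jQ_\omega$. We
define the mass and the height by
$$
M(\omega):=\norma{Q_\omega}_{L^2}^2\ ,\qquad S(\omega):=Q_\omega(0)^2\ .
$$
If $M'(\omega)>0$ then $Q_\omega$ is orbitally stable \cite{Wei86,GSS87}:
solutions starting close to it in $H^1$ stay close to its orbit under phase
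rotations and translations.

\begin{remark}
\label{r.pers}
By the implicit function theorem in $H^2_{\rm rad}$, a regular branch is
smooth in $\omega$ and persists under small perturbations of $g$. As a $C^k$
function of $\omega$, it depends continuously on $g\in C^{k+2}_{\rm loc}$.
Positivity persists because $Q$ is the lowest eigenfunction of $L_-$.
\end{remark}

We use a weak notion of asymptotic stability. It is implied by convergence
to a soliton plus a free wave, which is the conclusion of \cite{Bam13}.

\begin{definition}
A ground state is \emph{asymptotically stable} if, for every solution
starting close enough to it in $H^1$, there are a ground state $Q_+$ and
points $y(t)$ such that $|\psi(t,\cdot+y(t))|\to Q_+$ in $L^2_{\rm loc}$ as
$t\to+\infty$.

A \emph{breather} is a solution $\psi=e^{\im\omega t}u(\lambda t,|x|)$ such
that $u(\theta,\cdot)$ is smooth, exponentially decaying and $2\pi$-periodic
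in $\theta$, and $\max_x|\psi(t,x)|$ is not constant.
\end{definition}

\begin{remark}
\label{r.not}
A breather does not have the above convergence property. Indeed $y(t)$ would
be bounded, and by periodicity each $|u(\theta,\cdot)|$ would be a translate
of $Q_+$. So a ground state which is an $H^1$ limit of initial data of
breathers is not asymptotically stable.
\end{remark}

\begin{theorem}
\label{main.1}
There exists a compactly supported $C^\infty$ nonlinearity with a regular
branch such that
\begin{itemize}
\item[(1)] $M$ is strictly increasing, and every $Q_\omega$, $\omega\in\I$,
is orbitally stable;
\item[(2)] for some $\omega_\infty$ in the interior of $\I$ there are
breathers $\psi_j$ with $\psi_j(0)\to Q_{\omega_\infty}$ in $H^1$. In
particular $Q_{\omega_\infty}$ is not asymptotically stable.
\end{itemize}
\end{theorem}

In this example $M'(\omega_\infty)=0$. The second theorem gives examples with
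$M'>0$, close to any model which has a soliton of minimal mass of the
following kind.
\begin{itemize}
\item[(H3)] $M'$ has a zero of finite order at an interior point
$\omega_c\in\I$, it is positive on at least one side of $\omega_c$, and
$S'(\omega_c)\ne0$.
\end{itemize}

\begin{theorem}
\label{main.2}
Let $g_0$ fulfill (H1)--(H3); for instance $g_0(s)=s/(1+s)$. For every
$k\ge4$ and $\epsilon>0$ there is a function $g\in C^k$, smooth outside one
point, with $g-g_0$ compactly supported in $(0,\infty)$ and
$\norma{g-g_0}_{C^k}<\epsilon$, which has the following property. It has a
ground state which lies on a regular branch with $M'>0$, hence is orbitally
stable, and which is an $H^1$ limit of initial data of breathers, hence is
not asymptotically stable.
\end{theorem}

\begin{remark}
The theorem of \cite{Bam13} assumes both $g\in C^\infty$ and $M'>0$. Each of
our examples gives up one of these two assumptions. We do not decide whether
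there is a counterexample which fulfills both.
\end{remark}

\section{General framework}\label{s.frame}

Fix a nonlinearity $g_0$ and a ground state $Q$ of frequency $\omega$
fulfilling (H2), and put $s_*:=Q(0)^2$. Radial functions are regarded as
even functions of $r\in\R$, and $\T:=\R/2\pi\Z$. We have to solve
\begin{equation}
\label{P}
P(u,g):=(-\im\lambda\partial_\theta-\Delta+\omega)u-g(|u|^2)u=0\ .
\end{equation}
We work with \emph{reversible} functions, namely
$u(-\theta,r)=\overline{u(\theta,r)}$. Equivalently
$u=\sum u_n(r)e^{-\im n\theta}$ with real $u_n$.

We call $\nu>0$ an \emph{eigenfrequency} if the system
\begin{equation}
\label{eig}
L_+\xi_+=\nu\xi_-\ ,\qquad L_-\xi_-=\nu\xi_+
\end{equation}
has a nonzero radial solution in $H^2$. For $p_\pm=r\xi_\pm$ it becomes a
system on the half line, with $\Delta$ replaced by $\partial_r^2$. In the
variables $q_\pm=(p_+\pm p_-)/2$ it reads
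\begin{equation}
\label{q}
-q_\pm''+\kappa_\pm^2q_\pm=(Vq)_\pm\ ,\qquad \kappa_\pm^2=\omega\mp\nu\ ,
\end{equation}
where the matrix $V$ decays exponentially. The \emph{Jost solution} is
defined by
$$
q(r)=\binom{0}{e^{-\kappa_-r}}-\int_r^\infty
{\rm diag}\Big(\frac{\sinh\kappa_\pm(r'-r)}{\kappa_\pm}\Big)V(r')q(r')\,dr'\ .
$$
For $z,\nu\ge0$ one has
$e^{-\kappa_-z}|\sinh(\kappa_\pm z)/\kappa_\pm|\le1/\kappa_-$. So this
Volterra equation has a solution with $|q|\le Ce^{-\kappa_-r}$, continuous
in $\nu\ge0$ and analytic in $\nu>0$. For this solution we put
$$
D(\nu):=-p_-(0)\ ,\qquad\text{so that}\quad D(\nu)=1+O(\nu^{-1/2})
\quad\text{as }\nu\to\infty\ .
$$
Along a regular branch $D$ is smooth in $(\omega,\nu)$ for $\nu>0$.

Given $N\geq2$, consider the following assumptions on a number $\lambda_0>0$.
\begin{itemize}
\item[(R1)] $\lambda_0$ is an eigenfrequency, $2\lambda_0,\dots,N\lambda_0$
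are not, and $N\lambda_0<\omega$.
\item[(R2)] $n\lambda_0\ne\omega$ and $D(n\lambda_0)\ne0$ for all $n\ge1$.
\end{itemize}

\begin{theorem}
\label{t.br}
For every $k$ there is $N=N(k)$, independent of $g_0$ and $Q$, with the
following property. If (R1), (R2) hold, then for every small $a>0$ there is
a $C^\infty$ nonlinearity $g_a$ with
$$
{\rm supp}(g_a-g_0)\subset[s_*-5a,s_*+5a]\ ,\qquad
\norma{g_a-g_0}_{C^k}\le a^2\ ,
$$
which has a breather $e^{\im\omega t}u(\lambda t,|x|)$ such that
$$
\norma{u(\theta,\cdot)-Q}_{H^1}=O(a)\ ,\qquad
\max_r|u(\theta,r)|^2=s_*+a\cos\theta+O(a^2)\ .
$$
\end{theorem}

The proof occupies the rest of this section and the next two. Fix
$\varepsilon>0$ with $4\varepsilon^2<\omega-n\lambda_0$ for all $n\in\Z$
such that $n\lambda_0<\omega$. We use the norms
\begin{gather*}
\norma v_m:=\norma{\varpi v}_{C^m(\T\times\R)}\ ,\quad
\varpi:=\langle r\rangle e^{\varepsilon\langle r\rangle}\ ,\\
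|h|_m^2:=\norma h^2_{L^2(\T)}+\norma{\partial_\theta^mh}^2_{L^2(\T)}\ ,\qquad
[w]_m:=\sup_{r\ge0}e^{\varepsilon r}|w(\cdot,r)|_m\ .
\end{gather*}

\subsection{The approximate solution}

\begin{lemma}
\label{l.app}
There are polynomials $\lambda=\lambda_0+O(a)$ and $u^a=Q+O(a)$ in $a$, the
second with reversible coefficients having all norms $\norma\cdot_m$ finite,
such that
$$
\norma{P(u^a,g_0)}_0=O(a^{N+1})\ ,\qquad
|u^a(\theta,0)|^2=s_*+a\cos\theta+O(a^2)\ .
$$
\end{lemma}
\begin{proof}
Let $\xi\ne0$ solve \eqref{eig} with $\nu=\lambda_0$, and let $p$ be the
Jost solution. The Wronskian of $p$ and $r\xi$ is constant and vanishes at
infinity, so $p_+(0)\xi_+(0)+p_-(0)\xi_-(0)=0$. Since $p_-(0)\ne0$ and
$\xi(0)\ne0$, we get $\xi_+(0)\ne0$. Thus $\xi$ is unique up to a factor,
which we fix by $2Q(0)\xi_+(0)=1$.

Put $u^a=Q+\sum_{j=1}^Na^ju^{(j)}$ and $\lambda=\sum_{j<N}a^j\lambda_j$,
with $u^{(1)}=\xi_+\cos\theta-\im\xi_-\sin\theta$. At order $a^j$ we have a
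linear equation for $(u^{(j)},\lambda_{j-1})$, whose known term is a
reversible trigonometric polynomial of degree at most $j$. On the constant
term the linearized operator is $L_+$, which is invertible. On functions
$v_+\cos n\theta-\im v_-\sin n\theta$, $1\le n\le N$, it is the selfadjoint
Fredholm operator
$$
(v_+,v_-)\mapsto(L_+v_+-n\lambda_0v_-,\ L_-v_--n\lambda_0v_+)\ .
$$
This is invertible for $n\ge2$. For $n=1$ the solvability condition
determines $\lambda_{j-1}$, because
$\lambda_0\langle\xi_+,\xi_-\rangle=\langle L_-\xi_-,\xi_-\rangle>0$. By
\eqref{q}, the solutions and their derivatives are
$O(e^{-2\varepsilon r})$.
\end{proof}

From now on $\lambda$ is the number given by this lemma.

\subsection{A problem on the half line}

The differential of $P$ is given by
\begin{equation}
\label{DP}
r\,{\rm d}P(u,g)(v,\gamma)=\Le(rv)-r\gamma(|u|^2)u\ ,
\end{equation}
where $\Le$ is the real linear operator
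\begin{gather*}
\Le:=-\partial_r^2+\Nc\ ,\qquad \Nc:=-\im\lambda\partial_\theta+\omega-W\ ,\\
Ww:=g(|u|^2)w+2g'(|u|^2)\Re(\bar uw)u\ .
\end{gather*}
We write $\Le_0,W_0$ when $(u,g)=(Q,g_0)$. Because of radiation, one cannot
solve $\Le_0w=f$ with both exponential decay and $w(\cdot,0)=0$. One can
however impose half of the boundary condition.

\begin{lemma}
\label{l.G}
For $f$ reversible and $b$ real and odd, there is a reversible solution
$w=\G(f,b)$ of
$$
\Le_0w=f\quad(r>0)\ ,\qquad\Im w(\cdot,0)=b\ ,
$$
with $[w]_m\le C([f]_m+|b|_m)$, where $C$ is independent of $m$ and of small
$a$. The map $\G$ is linear and acts separately on each pair of harmonics
$\pm n$. Any solution with $[w]_0<\infty$ coincides with $\G(f,b)$ in the
harmonics with $|n|\lambda>\omega$.
\end{lemma}
\begin{proof}
The pair $(w_n,w_{-n})$ solves the inhomogeneous version of \eqref{q} with
$\nu=n\lambda$. Define a right inverse $G_n$ of
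$-\partial_r^2+\omega-n\lambda$ by the kernel
$$
\frac{e^{-\kappa|r-r'|}}{2\kappa}\quad\text{if }\omega-n\lambda=\kappa^2>0\ ,
\qquad
-\frac{\sin\kappa(r'-r)}{\kappa}\,1_{r'>r}\quad\text{if }
\omega-n\lambda=-\kappa^2<0\ .
$$
In both cases
$e^{\varepsilon(r-r')}|G_n(r,r')|\le C\langle n\rangle^{-1/2}e^{-\varepsilon|r-r'|}$.
By Minkowski's inequality, a Neumann series in the norm $[\cdot]_m$ solves
the equation simultaneously for all large $|n|$. For the remaining $n$ we
use the Neumann series on $[r_0,\infty)$, where $V$ is small, and continue
the solution of the ordinary differential equation to $r=0$.

The boundary condition prescribes $w_n(0)-w_{-n}(0)$ for $n\ge1$. We fulfill
it by adding a multiple of the Jost solution. This is a bounded operation,
since $\inf_n|D(n\lambda)|$ is bounded below for $\lambda$ near $\lambda_0$.

Finally let $n\lambda>\omega$. A homogeneous solution which is
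$O(e^{-\varepsilon r})$ fulfills
$q={\rm diag}(G_n,G_{-n})Vq+c\,(0,e^{-\kappa_-r})$ on $[r_0,\infty)$. So
such solutions are the multiples of the Jost solution, and uniqueness
follows.
\end{proof}

\section{The linearized equation}\label{s.lin}

In this section $(u,g)$ is a smooth pair, with $u$ reversible, such that for
some $\Lambda\ge1/a$
\begin{itemize}
\item[(B1)] $\norma{u-u^a}_{100}+\norma{g-g_0}_{C^{100}}\le a^2$;
\item[(B2)] $\norma{u-u^a}_m+\norma{g-g_0}_{C^m}\le K_m\Lambda^m$ for all
$m\ge1$.
\end{itemize}
The sequence $K_m$ will be fixed in sect.~\ref{s.iter}. The constants implied
by $\lesssim$ may depend on the number of derivatives involved, but never on
$a$, $\Lambda$ or $(u,g)$. The smallness required of $a$ will not depend on
the number of derivatives.

Put $\rho:=|u|^2$. It is a smooth function of $\theta$ and $y=r^2\ge0$, even
in $\theta$. For some fixed $y_0>0$, the derivative $\rho_y$ is negative and
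bounded away from zero on $y\le y_0$, while $s_*-\rho$ is positive and
bounded away from zero on $y\ge y_0$. Introduce the variable
$$
\sigma:=\frac{s-s_c}{\alpha}\ ,\qquad
s_c:=\frac{\rho(0,0)+\rho(\pi,0)}2\ ,\qquad
\alpha:=\frac{\rho(0,0)-\rho(\pi,0)}2=a+O(a^2)\ .
$$
Let $\sigma(\theta,r)$ be its value at $s=\rho(\theta,r)$, and
$\sigma_0(\theta):=\sigma(\theta,0)=\cos\theta+O(a)$. Then
$\sigma(\theta,r)\le1$. By the Morse lemma
$\sigma_0=\cos\vartheta(\theta)$, where $\vartheta=\theta+O(a)$ is an odd
diffeomorphism of $\T$.

All our auxiliary functions are obtained from $u,g$ by a fixed number of
elementary operations: products, compositions, derivatives, passage from $r$
to $y$, Taylor division, division by $\alpha$, and the implicit function
theorem with bounded inverse. By (B1), (B2) and the chain rule, their $C^m$
norms are $\lesssim1$ for $m\le20$, and $\lesssim\Lambda^{cm}$ for all $m$,
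with an absolute constant $c$. This applies in particular to $W$, to
$\vartheta^{\pm1}$, and to $\sigma$ as a function of $(\theta,r/\sqrt a)$ in
bounded sets. We take for $c_0$ a large absolute integer and put
$$
\Lambda_1:=\Lambda^{c_0}\ ,\qquad\mu:=\Lambda_1^2\ ,\qquad
\ell:=\sqrt a/\mu\ .
$$
The above $C^m$ norms are then $\lesssim\Lambda_1^{(m-2)_+}$.

\begin{lemma}
\label{l.reg}
Let $w$ be reversible, $\Le w=f$ and $w(\cdot,0)=b+A_0h$, where $h$ is real,
$|A_0-1|\lesssim a$ and $|\partial_\theta^jA_0|\lesssim\Lambda_1^j$. Then
for $j\ge1$, whenever the right hand side is finite,
$$
[w]_j+|h|_j\lesssim[f]_j+|b|_j+\sum_{i<j}\Lambda_1^{j-i}\big([w]_i+|h|_i\big)\ .
$$
\end{lemma}
\begin{proof}
Apply Lemma~\ref{l.G} to $\Le_0w=f+(W-W_0)w$, with boundary datum
$\Im b+h\Im A_0$, and bound the harmonics $|n|\lambda<\omega$ by $[w]_0$.
Estimate $h$ from $h\Re A_0=\Re(w(\cdot,0)-b)$. In the Leibniz formula, the
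terms in which all the derivatives fall on $w$ or $h$ contribute at most
$Ca([w]_j+|h|_j)$, with $C$ independent of $j$. They are absorbed on the
left. To justify this, first replace one derivative by a difference
quotient.
\end{proof}

\subsection{A class of conormal functions}

Define $R(\theta)>0$ by $\sigma(\theta,R(\theta))=-1-\mu^{-2}$. The function
$Z=R^2/a$ fulfills $Z\gtrsim\mu^{-2}$ and
$|Z^{(j)}|\lesssim\mu^{(j-2)_+}$. Since it is positive,
$|Z'|\lesssim\sqrt Z$. Hence $|Z^{(j)}|\lesssim\mu^{j-1}\sqrt Z$ for
$j\ge1$, and the chain rule gives
\begin{equation}
\label{R}
|R^{(j)}|\lesssim\sqrt a\,\mu^{j-1}\ ,\qquad j\ge1\ .
\end{equation}
We put
$$
X:=\partial_\theta+R'(\theta)\partial_r\ ,\qquad
d(\sigma):=\big||\sigma|-1\big|+\mu^{-2}\ ,\qquad
\tau(r):=\begin{cases}\ell^{-1}&r\le\ell\\ \mu^3&r>\ell\ .\end{cases}
$$
Note that $X$ commutes with translations in $r$, and that
$\mu\le\ell^{-1}\le\tau$.

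\begin{definition}
For a smooth function $w$ on $\T\times[0,\infty)$ we write $w\prec\eta$ if
\begin{equation}
\label{prec}
|X^j\partial_r^kw|\lesssim\eta\,\mu^j\tau(r)^ke^{-\varepsilon r}
\qquad\text{for all }j,k\ge0\ .
\end{equation}
A smooth radial function $v$ has \emph{size} $\eta$ if $(1+r)v\prec\eta$. A
real function $\gamma(s)$ has \emph{size} $\eta$ if it is supported in
$-2\le\sigma\le3$ and
\begin{equation}
\label{size}
|\partial_\sigma^k\gamma|\lesssim\eta\,\big(\mu/\sqrt{d(\sigma)}\big)^k
\qquad\text{for all }k\ge0\ .
\end{equation}
\end{definition}

\begin{remark}
\label{r.class}
The following facts follow from \eqref{R} and the Leibniz formula.
\begin{itemize}
\item[(i)] On any region, the family of bounds
$|X^j\partial_r^kw|\lesssim\eta\mu^j\ell^{-k}e^{-\varepsilon r}$ is
equivalent to the same family with $\partial_\theta$ in place of $X$. So
$w\prec\eta$ implies $|w(\cdot,0)|_j\lesssim\eta\mu^j$. It also implies that
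ordinary derivatives of order $m$ are
$\lesssim\eta\mu^{3m}e^{-\varepsilon r}$ everywhere.
\item[(ii)] Sizes multiply under products. They are preserved by
multiplication by functions which fulfill \eqref{prec} with $\eta=1$ and
without the exponential. Examples are $u$ and $g^{(i)}(\rho+\tilde\rho)$,
where $i\le2$, $\tilde\rho\prec\mu^{-3}$ and $\rho+\tilde\rho\ge0$. If
$\gamma$ has size $\eta$, then $\partial_s\gamma$ has size $\mu^3\eta$.
\item[(iii)] If $w\prec\eta$ and $w(\cdot,0)=0$, then
$(1+r)w/r\prec\eta/\ell$. For $r\le\ell$ write
$w/r=\int_0^1w_r(\theta,tr)dt$ and use (i). For $r>\ell$ use
$|R'|/r\lesssim\mu$.
\end{itemize}
\end{remark}

\begin{lemma}
\label{l.comp}
If $\gamma$ has size $\eta$ and $\tilde\rho\prec\mu^{-3}$ is real, then
$\gamma(\rho+\tilde\rho)\prec\eta$.
\end{lemma}
\begin{proof}
Only the region $r\lesssim\sqrt a$ matters. We claim that there
\begin{equation}
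\label{claim}
|X^j\partial_r^k\sigma|\lesssim\mu^{j-1}\tau^k\sqrt{d(\sigma)}\ ,\qquad j+k\ge1\ .
\end{equation}
Since $\sqrt d\ge\mu^{-1}$ and $\tilde\rho/\alpha\prec\mu^{-2}$, the same
bound then holds for $\sigma+\tilde\rho/\alpha$, at which $d$ has a
comparable value. The lemma follows from \eqref{size} and the chain rule.

To prove \eqref{claim}, note that by \eqref{R} the operator $X^j$, $j\ge1$,
is a sum of monomials in $\partial_\theta,\sqrt a\,\partial_r$ of orders
$1\le i\le j$, with coefficients $O(\mu^{j-i})$. Therefore
\begin{equation}
\label{mixed}
|X^j(\sqrt a\,\partial_r)^k\sigma|\lesssim\mu^{j+k-2}\qquad
\text{if }k\ge1\ ,\ j+k\ge2\ .
\end{equation}
Also $|\partial_r\sigma|\lesssim r/a\lesssim\mu^{-2}\tau(r)$. This settles
the case $k\ge1$.

Let $k=0$. The function $X^j\sigma$ vanishes on the level curve
$r=R(\theta)$. By \eqref{mixed},
$$
|X^j\sigma|\lesssim\mu^{j-1}\frac{|r-R|}{\sqrt a}
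\le\mu^{j-1}\Big(\frac{|r^2-R^2|}a\Big)^{1/2}
\lesssim\mu^{j-1}|\sigma+1+\mu^{-2}|^{1/2}\ ,
$$
which is \eqref{claim} where $\sigma\le0$. Where $\sigma\ge0$, we use that
$1-\sigma$ is nonnegative and has bounded second derivatives in
$(\theta,r/\sqrt a)$. Its gradient is thus $O(\sqrt{1-\sigma})$, and
$|X^j\sigma|\lesssim\mu^{j-1}\sqrt{1-\sigma}+\mu^{j-2}$.
\end{proof}

The next lemma removes the fast transversal oscillations from a source.

\begin{lemma}
\label{l.red}
For every $m$, a reversible $f\prec\eta$ has a decomposition
$f=\Le w^\natural+f^\flat$, linear in $f$ and with reversible terms, such
that $w^\natural\prec\eta$ and
\begin{equation}
\label{flat}
|\partial_\theta^j\partial_r^kf^\flat|\lesssim\eta\,\mu^j\ell^{-k}e^{-\varepsilon r}
\qquad\text{for }j+k\le m\ ,\ r\ge0\ .
\end{equation}
\end{lemma}
\begin{proof}
Fix a smooth $\chi$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on
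$[1,\infty)$. Put $e(z):=-z\chi(z/\ell)$ and
$$
Ef(r):=\int_0^\infty e(z)f(r+z)dz\ ,\qquad
E_1f(r):=\int_0^\infty e''(z)f(r+z)dz\ .
$$
These operators commute with $X$ and $\partial_r$, and
$-\partial_r^2E=1-E_1$. Since $e''$ vanishes near $0$, all $r$-derivatives of
$E_1f$ can be put on the kernel. So $E_1f$ fulfills \eqref{flat} for all
$j,k$, by Remark~\ref{r.class}(i).

Next, $Ef\prec\ell^2\eta$ and
$\partial_rEf=-\int_0^\infty e'(z)f(r+z)dz\prec\ell\eta$. For $r>\ell$ this
is immediate. For $r\le\ell$ the higher $r$-derivatives are estimated by
$\partial_r^2Ef=E_1f-f$. Writing $\partial_\theta=X-R'\partial_r$ we obtain
$\Nc Ef\prec(\mu\ell^2+\sqrt a\,\ell)\eta$, hence $\Nc Ef\prec\eta/\mu$.

As $\Le E=1-E_1+\Nc E$, the lemma holds with
$$
\tilde f:=\sum_{i<3m}(-\Nc E)^if\ ,\qquad w^\natural:=E\tilde f\ ,\qquad
f^\flat:=E_1\tilde f+(-\Nc E)^{3m}f\ .
$$
Indeed the last term is $\prec\mu^{-3m}\eta$, so it fulfills \eqref{flat} by
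Remark~\ref{r.class}(i).
\end{proof}

\subsection{The correction of the nonlinearity}

Let $I^\beta F(\sigma):=\Gamma(\beta)^{-1}\int_0^\infty z^{\beta-1}F(\sigma-z)dz$,
and let $T_n$ be the Chebyshev polynomials. Expand a real even
$h\in H^5(\T)$ as $h=\sum_{n\ge0}\hat h_n\cos n\vartheta(\theta)$ and put
\begin{gather*}
F_h(\sigma):=\sum_{n\ge0}\hat h_nT_n(\sigma)\,
\chi\big(\langle n\rangle^2(|\sigma|-1)\big)\ ,\qquad
\tilde\gamma_h:=I^{1/2}F_h''\ ,\\
\gamma_h(s):=c_*\alpha^{-3/2}\chi(\sigma-2)\tilde\gamma_h(\sigma)\ ,\qquad
c_*:=\frac{2b_*^{3/2}}{Q(0)\Gamma(3/2)}\ ,\quad b_*:=-Q(0)Q''(0)\ .
\end{gather*}
Then $F_h$ is supported in $[-2,2]$, and $\tilde\gamma_h$ solves the Abel
equation
\begin{equation}
\label{abel}
(I^{3/2}\tilde\gamma_h)(\sigma_0(\theta))=F_h(\sigma_0(\theta))=h(\theta)\ .
\end{equation}

\begin{lemma}
\label{l.gamma}
One has $\sup|F_h''|+\sup_{\sigma\le3}|\tilde\gamma_h|\lesssim|h|_5$. If
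$|h|_m\lesssim\eta\mu^m$ for all $m$, then $\gamma_h$ has size $\mu^6\eta$.
\end{lemma}
\begin{proof}
Let $n\ge1$ and $|\sigma|\le1+n^{-2}$. The polynomial
$T_n=\cos(n\arccos\cdot)$ is bounded, uniformly in $n$, on the complex disc
with center $\sigma$ and radius $n^{-2}+n^{-1}||\sigma|-1|^{1/2}$. By the
Cauchy estimates, the $k$-th derivative of the $n$-th term of $F_h$ is
bounded by a constant times
$$
|\hat h_n|\min\Big(n^2,\frac n{||\sigma|-1|^{1/2}}\Big)^k
\lesssim|\hat h_n|\Big(1+\frac n\mu\Big)^{2k}\Big(\frac\mu{\sqrt d}\Big)^k\ .
$$
The first statement follows from
$\sum\langle n\rangle^4|\hat h_n|\lesssim|h|_5$.

In the second case $h\circ\vartheta^{-1}$ obeys the same bounds as $h$, and
summation gives $|F_h^{(k)}|\lesssim\mu\eta(\mu/\sqrt d)^k$. So $F_h''$
fulfills \eqref{size} with $\mu^5\eta$. The same is true of $I^{1/2}F_h''$
at any point $\sigma\le3$. To see this, split the integral by a smooth
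cutoff at $z\sim d(\sigma)/2$. In the inner part let the derivatives fall on
$F_h''$. In the outer part let them fall on the kernel, where each costs
$1/d\le\mu/\sqrt d$. Finally $\alpha^{-3/2}\lesssim\mu$.
\end{proof}

The following lemma says that $\gamma_h(\rho)u$ acts as a point source of
strength proportional to $h$. Its proof is deferred to
Appendix~\ref{a.par}.

\begin{lemma}
\label{l.par}
For every $m\ge5$ there are linear maps $h\mapsto w_h,\E h,\Tc h$, defined
on real even $h\in H^5$ and with reversible values, such that
\begin{equation}
\label{par.0}
\Le w_h=r\gamma_h(\rho)u+\E h\ ,\qquad w_h(\cdot,0)=-\Tc h\ .
\end{equation}
For a function $A_0$ as in Lemma~\ref{l.reg}, independent of $m$, and for
$j\le m$, one has
\begin{equation}
\label{par.m}
[w_h]_0+[\E h]_j+|\Tc h-A_0h|_j\lesssim\Lambda_1^m|h|_5+\sum_{i<j}\Lambda_1^{j-i}|h|_i\ .
\end{equation}
The maps corresponding to $m=5$ also fulfill
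\begin{equation}
\label{par.5}
[w_h]_0\lesssim|h|_5\ ,\qquad[\E h]_5+|\Tc h-h|_5\lesssim a|h|_5\ .
\end{equation}
\end{lemma}

\subsection{The right inverse}

The point of the next statement is that the datum and the solution are
measured with the same parameter $\mu$.

\begin{proposition}
\label{p.inv}
If $f$ is reversible and has size $\eta$, then
${\rm d}P(u,g)(v,\gamma)=f$ has a solution, with $v$ reversible, such that
$v$ and $\gamma$ have size $\mu^{15}\eta$.
\end{proposition}
\begin{proof}
By \eqref{DP} we look for $h$ and $w=rv$ such that
\begin{equation}
\label{goal}
\Le w=rf+r\gamma_h(\rho)u\ ,\qquad w(\cdot,0)=0\ .
\end{equation}
For a given $m$, write $rf=\Le w^\natural+f^\flat$ by Lemma~\ref{l.red}, and
$w=w^\natural+w_h+z$ with $w_h$ from Lemma~\ref{l.par}. Then \eqref{goal} is
equivalent to
\begin{equation}
\label{z}
\Le z=f^\flat-\E h\ ,\qquad z(\cdot,0)=\Tc h-w^\natural(\cdot,0)\ .
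\end{equation}

\emph{Existence.} Take $m=5$ and put $b:=\Tc h-h-w^\natural(\cdot,0)$. It is
enough to solve
$$
z=\G\big(f^\flat-\E h+(W-W_0)z,\ \Im b\big)\ ,\qquad
h=\Re\big(z(\cdot,0)-b\big)\ .
$$
Insert the first equation in the second. By Lemma~\ref{l.G}, \eqref{par.5}
and (B1), the resulting affine map has Lipschitz constant $O(a)$ in the norm
$[z]_5+|h|_5$. Its fixed point gives a solution of \eqref{goal} with
$[w]_0+|h|_5\lesssim\mu^5\eta$.

\emph{Estimate of $h$.} Keep this solution $(w,h)$, and decompose it using an
arbitrary $m\ge5$. The new $z$ fulfills \eqref{z} and
$[z]_0\lesssim\Lambda_1^m\mu^5\eta$. By Lemma~\ref{l.reg}, \eqref{par.m} and
induction on $j\le m$,
$$
[z]_j+|h|_j\lesssim\big(\mu^j+\Lambda_1^{m+j}\big)\mu^5\eta\ .
$$
Since $\mu=\Lambda_1^2$, we get $|h|_m\lesssim\mu^{m+5}\eta$ for every $m$.
By Lemma~\ref{l.gamma}, $\gamma:=\gamma_h$ has size $\mu^{11}\eta$.

\emph{Estimate of $w$.} By Lemma~\ref{l.comp}, the whole right hand side of
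\eqref{goal} is $\prec\mu^{11}\eta$. Apply Lemma~\ref{l.red} to it, with
arbitrary $m$, and write it as $\Le\tilde w^\natural+\tilde f^\flat$. The
function $\tilde z:=w-\tilde w^\natural$ solves
$\Le\tilde z=\tilde f^\flat$ with boundary value
$-\tilde w^\natural(\cdot,0)$. Lemma~\ref{l.reg} with $h=0$ gives
$[\tilde z]_j\lesssim\mu^{j+11}\eta$ for $j\le m$. Now use the Sobolev
inequality in $\theta$, the equation
$\partial_r^2\tilde z=\Nc\tilde z-\tilde f^\flat$, and interpolation on
intervals of length $\ell$ for the first $r$-derivative. This yields
$$
|\partial_\theta^j\partial_r^k\tilde z|\lesssim
\mu^{12}\eta\,\mu^j\ell^{-k}e^{-\varepsilon r}\ ,\qquad j+k\le m-2\ .
$$
As $m$ is arbitrary, $w$ is smooth and $w\prec\mu^{12}\eta$.

The right hand side of \eqref{goal} is odd in $r$, the coefficients of $\Le$
are even, and $w(\cdot,0)=0$. By induction all $r$-derivatives of $w$ of even
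order vanish at $r=0$. So $v=w/r$ is a smooth radial function, and
Remark~\ref{r.class}(iii) gives its size.
\end{proof}

\section{The iteration}\label{s.iter}

Let $\Pi_\Lambda$ be the Fourier multiplier with symbol
$\chi(|\cdot|/\Lambda)$, on $\T\times\R$ or on $\R$. Let
$\chi_a(s):=\chi(|s-s_*|/a-4)$. For $\gamma$ supported in $|s-s_*|\le4a$
define
$$
{\mathcal S}_\Lambda(v,\gamma):=
\big(\varpi^{-1}\Pi_\Lambda(\varpi v),\ \chi_a\Pi_\Lambda\gamma\big)\ .
$$
This operator preserves evenness in $r$ and reversibility. Write
$\norma{(v,\gamma)}_m:=\norma v_m+\norma\gamma_{C^m}$. For $\Lambda\ge1/a$
there are universal constants $K_m$ such that
\begin{equation}
\label{smooth}
\norma{{\mathcal S}_\Lambda(v,\gamma)}_m\le\tfrac12K_m\Lambda^m\norma{(v,\gamma)}_0\ ,
\quad
\norma{(1-{\mathcal S}_\Lambda)(v,\gamma)}_2\lesssim\Lambda^{2-m}\norma{(v,\gamma)}_m\ ,
\end{equation}
the second bound being for $m\ge2$. These are the constants used in (B2).
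Put $b_0:=8c_0$ and $\Lambda':=\mu^4=\Lambda^{b_0}$.

\begin{lemma}
\label{l.step}
Assume (B1), (B2) and $\delta:=\norma{P(u,g)}_0\le\Lambda^{-35b_0}$. If $a$
is small, there is a smooth pair $(u_1,g_1)$, with $u_1$ reversible and
$g_1-g$ supported in $|s-s_*|\le5a$, such that for all $m$
\begin{equation}
\label{step}
\norma{(u_1-u,g_1-g)}_m\le\tfrac12K_m\Lambda'^m\delta^{1/4}\ ,\qquad
\norma{P(u_1,g_1)}_0\lesssim\delta^{3b_0}+\Lambda'^{-m}\ .
\end{equation}
\end{lemma}
\begin{proof}
The hypothesis reads $\delta\le\mu^{-140}$. By (B2),
$\norma{P(u,g)}_m\lesssim\Lambda^{2m+2}$. Interpolation gives
$\norma{P(u,g)}_m\lesssim\delta^{1/2}\Lambda^{2m+1}$, so $P(u,g)$ has size
$\eta_0:=\mu\delta^{1/2}$.

Starting from $(U_0,\Gamma_0)=0$, use Proposition~\ref{p.inv} to define
\begin{gather*}
e_i:=P(u+U_i,g+\Gamma_i)\ ,\qquad{\rm d}P(u,g)(v_i,\gamma_i)=-e_i\ ,\\
(U_{i+1},\Gamma_{i+1}):=(U_i+v_i,\Gamma_i+\gamma_i)\ .
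\end{gather*}
We claim that $e_i$ has size $\eta_i:=\delta^{i/4}\eta_0$ for $i\le12b_0$.
If this holds up to $i$, then $(v_i,\gamma_i)$ has size $\mu^{15}\eta_i$.
For $0\le t\le1$ the pair $(U,\Gamma):=(U_i+tv_i,\Gamma_i+t\gamma_i)$ has
size $\mu^{15}\eta_0\le\mu^{-3}$. We have
$$
e_{i+1}=\int_0^1\big[{\rm d}P(u+U,g+\Gamma)-{\rm d}P(u,g)\big](v_i,\gamma_i)\,dt\ .
$$
The integrand contains no differential operator. By the fundamental theorem
of calculus, each of its terms is a product of three kinds of factors:
multipliers as in Remark~\ref{r.class}(ii), a factor $U$, $\Gamma$ or
$\Gamma'$, and a factor $v_i$, $\gamma_i$ or $\gamma_i'$. At most one primed
factor occurs. The functions of $s$ are evaluated at points
$\rho+\tilde\rho$ with $\tilde\rho\prec\mu^{-3}$. By Lemma~\ref{l.comp},
$e_{i+1}$ has size $\mu^{33}\eta_0\eta_i\le\eta_{i+1}$. This proves the
claim. The number of steps is fixed, so the constants are uniform.

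Let now $(U,\Gamma)$ be the pair with index $12b_0$. For small $a$,
$$
\norma{(U,\Gamma)}_0\le\delta^{1/4}\ ,\qquad
\norma{(U,\Gamma)}_m\lesssim\mu^{3m}\delta^{1/4}\ ,\qquad
\norma{P(u+U,g+\Gamma)}_0\lesssim\delta^{3b_0}\ ,
$$
and $\Gamma$ is supported in $|s-s_*|\le4a$. Put
$(u_1,g_1):=(u,g)+{\mathcal S}_{\Lambda'}(U,\Gamma)$. The map $P$ is
Lipschitz from $\norma\cdot_2$ to $\norma\cdot_0$ on bounded sets. By
\eqref{smooth}, the smoothing changes $P$ by
$O(\Lambda'^{2-m}\mu^{3m})=O(\mu^{8-m})$ for every $m$. This gives
\eqref{step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.br}]
We may assume $k\ge100$. Take $N:=4b_0(k+3)$. Start from $(u^a,g_0)$ and
apply Lemma~\ref{l.step} repeatedly, with the parameters
$\Lambda^{(j)}:=a^{-b_0^j}$, $j\ge0$. Let $\delta_j$ be the successive
errors. By Lemma~\ref{l.app}, $\delta_0\le(\Lambda^{(0)})^{-N}$. By
\eqref{step}, for every $p\ge N$,
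\begin{equation}
\label{rec}
\delta_j\le(\Lambda^{(j)})^{-p}\quad\Longrightarrow\quad
\delta_{j+1}\le C_p(\Lambda^{(j+1)})^{-3p}\ .
\end{equation}
So for small $a$ the bound $\delta_j\le(\Lambda^{(j)})^{-N}$ propagates. The
$j$-th increment is then at most $K_k(\Lambda^{(j+1)})^{-3}$ in the norm
$\norma\cdot_k$. The sum of these numbers is less than $a^2$, so (B1)
propagates. Condition (B2) propagates by \eqref{step}.

If $\delta_j\le(\Lambda^{(j)})^{-p}$ for all large $j$, then by \eqref{rec}
the same holds with $2p$. Hence it holds for every $p$, and by \eqref{step}
the sequence converges in all the norms $\norma\cdot_m$. The limit solves
\eqref{P} and fulfills (B1). In particular $|u(\theta,\cdot)|$ is maximal at
$r=0$, and the remaining statements follow from Lemma~\ref{l.app}.
\end{proof}

\section{Ground states near a critical point of the mass}\label{s.nls}

Along a regular branch we put $\zeta:=\partial_\omega Q_\omega$, so that
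$L_+\zeta=-Q$ and $M'=2\langle\zeta,Q\rangle$. The action is
$$
\A_\omega(\psi):=\frac12\int\Big(|\nabla\psi|^2+\omega|\psi|^2-G(|\psi|^2)\Big)dx\ ,
\qquad G(s):=\int_0^sg\ ,
$$
and $\frac d{d\omega}\A_\omega(Q_\omega)=M/2$.

\subsection{Verification of (R1) and (R2)}

\begin{proposition}
\label{p.fold}
Assume (H1)--(H3), and choose a side of $\omega_c$ on which $M'>0$. For every
$N$ there are frequencies $\omega$ on that side, arbitrarily close to
$\omega_c$, at which (R1), (R2) hold for some $\lambda_0$. At such a
frequency this property persists under small perturbations of $(\omega,g)$
in $\R\times C^4$.
\end{proposition}
\begin{proof}
A number $\nu>0$ is an eigenfrequency if and only if the selfadjoint operator
$L_--zL_+^{-1}$, $z=\nu^2$, has a kernel in the radial functions. For small
$z$ its spectrum near zero consists of one simple eigenvalue $e(\omega,z)$.
Perturbation theory gives
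$$
e(\omega,z)=z\Big(\frac{M'(\omega)}{2M(\omega)}+z\,e_2(\omega,z)\Big)\ ,\qquad
e_2(\omega_c,0)=-\frac{\langle L_-^{-1}\zeta,\zeta\rangle}{M(\omega_c)}<0\ ,
$$
with $e_2$ smooth. So there is $\nu_0>0$ such that, for $\omega$ near
$\omega_c$ on the chosen side, there is exactly one eigenfrequency
$\lambda_0(\omega)$ in $(0,\nu_0]$. Moreover $\lambda_0^2/M'$ is smooth and
positive up to $\omega_c$. This gives (R1) near $\omega_c$. If $l$ is the
order of the zero of $M'$, then $\omega=\Omega(\lambda_0^{2/l})$ with
$\Omega$ smooth and $\Omega(0)=\omega_c$.

We come to (R2). Let $p$ be the Jost solution. Integrate the equation for
$p_-$ against $rQ$ and, at $\nu=0$, the equation for $p_+$ against $r\zeta$.
This gives
\begin{equation}
\label{jost}
D(\nu)Q(0)=\nu\int_0^\infty p_+rQ\,dr\ ,\qquad
\int_0^\infty p_+rQ\,dr\Big|_{\nu=0}=-p_+(0)\zeta(0)\ .
\end{equation}
At $\nu=0$ and $\omega=\omega_c$ we have $p_+(0)\ne0$ by (H2) and
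$\zeta(0)\ne0$ by (H3). Hence, for $\omega$ near $\omega_c$, all positive
zeros of $D(\omega,\cdot)$ lie in a fixed compact interval
$J\subset(0,\infty)$. The functions
$$
\nu\mapsto D\big(\Omega((\nu/n)^{2/l}),\nu\big)
$$
converge in $C^\infty(J)$, as $n\to\infty$, to the nonzero analytic function
$D(\omega_c,\cdot)$. By Rolle's theorem each of them has finitely many zeros
when $n$ is large. If $\omega$ is close to $\omega_c$ and
$D(\omega,n\lambda_0(\omega))=0$, then $n$ is large and
$n\lambda_0(\omega)$ is one of these zeros. This excludes countably many
$\omega$. So does the condition $n\lambda_0\ne\omega$, because
$\lambda_0(\omega)/\omega$ is strictly monotone near $\omega_c$.

Finally, the simple zero $z=\lambda_0^2$ of $e$ depends continuously on
$(\omega,g)$ and remains the only one in $(0,\nu_0^2]$. The function $D$ is
also continuous in $(\omega,g)$, and tends to $1$ uniformly as
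$\nu\to\infty$. So (R1), (R2) amount to finitely many open conditions.
\end{proof}

\begin{remark}
By Theorem~\ref{t.br} and Proposition~\ref{p.fold}, every $g_0$ fulfilling
(H1)--(H3) is a limit, in the $C^\infty$ topology, of nonlinearities which
have a breather.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main.2}]
Choose $\omega_1$ by Proposition~\ref{p.fold} with $N=N(k)$, so close to
$\omega_c$ that $S'(\omega_1)\ne0$. After reducing $\epsilon$, there is an
interval $[s_1,s_\infty]$, $s_1<s_\infty$, with the following property. For
every smooth $g$ with $\norma{g-g_0}_{C^k}<\epsilon$, each point of the
interval is the height of a ground state of the perturbed branch, with
frequency near $\omega_1$, at which (R1), (R2) hold and $M'$ is bounded
below by a positive constant.

Fix a sequence $s_j$ increasing strictly to $s_\infty$. Define $g_j$ by
applying Theorem~\ref{t.br} to $g_{j-1}$ and its ground state of height
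$s_j$. Take the amplitudes $a_j$ so small that $\sum a_j^2<\epsilon$, that
the intervals $[s_j-5a_j,s_j+5a_j]$ are disjoint and contained in
$(0,s_\infty)$, and that the breather $\psi_j$ starts within $1/j$ of that
ground state in $H^1$.

Then $g_j$ converges in $C^k$ to a function $g$ which is smooth outside
$s_\infty$. We have $|\psi_j|^2\le s_j+2a_j$, and $g=g_j$ on this range. So
$\psi_j$ is a breather for $g$. By Remark~\ref{r.pers}, $\psi_j(0)$ converges
to the ground state of $g$ of height $s_\infty$. The saturable nonlinearity
is treated in Appendix~\ref{a.sat}.
\end{proof}

\subsection{The smooth example}

To obtain a $C^\infty$ limit we need $N\to\infty$, so the breathers will
accumulate at a zero of $M'$. We keep that ground state stable by making it
an inflection point of the mass. The next lemma is a case of the theory of
\cite{GSS87,Mae12}; we include the short proof.

\begin{lemma}
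\label{l.orb}
On a regular branch, let $M$ be strictly increasing and $M'(\omega_0)=0$ at
an interior point. Then $Q_{\omega_0}$ is orbitally stable.
\end{lemma}
\begin{proof}
At $\omega_0$ we have $\langle L_+\zeta,\zeta\rangle=0$. If a real radial
$v\perp Q$ had $\langle L_+v,v\rangle<0$, then by (H2) the form would be
positive on the vector $\zeta$, which is $L_+$-orthogonal to $v$. So
$L_+\ge0$ on $Q^\perp$. A null vector of this form fulfills $L_+v\in\R Q$,
hence is a combination of $\zeta$ and the $\partial_jQ$. Therefore the
Hessian of $\A_{\omega_0}$ at $Q$ is coercive in $H^1$ on the real orthogonal
complement of $Q,\zeta,\im Q,\partial_jQ$.

Let $\psi$ start $\delta$-close to $Q_{\omega_0}$. As long as it stays near
the orbit we can write it, up to phase and translation, as $Q_\omega+v$, with
$v$ orthogonal to $\zeta,\im Q,\partial_jQ$ (taken at $\omega_0$). Then
$$
\A_\omega(\psi)\ge\A_\omega(Q_\omega)+c\norma v_{H^1}^2-C\langle v,Q_\omega\rangle^2\ .
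$$
Put $\tilde M:=M-M(\omega_0)$. Conservation of mass and energy gives
\begin{gather*}
2\langle v,Q_\omega\rangle=-\tilde M(\omega)-\norma v^2_{L^2}+O(\delta)\ ,\\
\A_\omega(\psi)-\A_\omega(Q_\omega)=-\frac12\int_{\omega_0}^\omega\tilde M+O(\delta)\ .
\end{gather*}
Hence
$\int_{\omega_0}^\omega\tilde M+\norma v^2_{H^1}\le C\delta+C\tilde M(\omega)^2$.
Since $M'(\omega_0)=0$, the term
$\tilde M(\omega)^2=2\int_{\omega_0}^\omega\tilde MM'$ is absorbed on the
left. The integral $\int_{\omega_0}^\omega\tilde M$ is positive for
$\omega\ne\omega_0$, so a continuity argument concludes the proof.
\end{proof}

If $g$ is replaced by $g+t\varphi$, and $\Phi(s):=\int_0^s\varphi$, then
$\partial_t[\A_\omega(Q_\omega)]=-\frac12\int\Phi(Q_\omega^2)dx$.
Differentiating twice in $\omega$ we get
\begin{equation}
\label{var}
\partial_tM'(\omega)=-\partial_\omega^2\int\Phi(Q_\omega^2)\,dx\ .
\end{equation}

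\begin{lemma}
\label{l.start}
There are a compactly supported nonlinearity $g_0$, a regular branch on an
interval $\I$, and an integer $l\ge2$ such that $\min_\I M'=0$ and
\begin{equation}
\label{open}
M'>0\ \text{on }\partial\I\ ,\qquad S'>0\ \text{ and }\ M^{(l)}\ne0\ \text{ on }\I\ .
\end{equation}
\end{lemma}
\begin{proof}
For $g=s^{2/3}$ the ground states $\omega^{3/4}Q_1(\sqrt\omega\,x)$,
$1/2\le\omega\le2$, fulfill (H2) \cite{Wei85,Kwo89}, with $M'=0$ and $S'>0$.
The function $Q\mapsto|Q|^{4/3}Q$ is $C^2$. So the branch for
$s^{2/3}+t\varphi$ is $C^2$ in $(\omega,t)$, and \eqref{var} applies. For
$\varphi=s^n$, $n=1,2,3$, it gives at $t=0$ a nonzero multiple of
$\omega^{3n/2-2}$. Hence for $|\beta|\le1/10$ there is a polynomial
$\varphi_\beta$, continuous in $\beta$, with
$$
\partial_tM'\big|_{t=0}=\omega^{-1/2}\big((\omega^{3/2}-1)^2+\beta\big)\ .
$$
Fix a small $t>0$. Then $S'>0$, $M'>0$ at both endpoints, and $\min M'$ has
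opposite signs for $\beta=\pm1/10$.

These properties persist if $s^{2/3}$ is replaced by $s(\epsilon+s)^{-1/3}$
with $\epsilon$ small, because
$Q^3(\epsilon+Q^2)^{-1/3}\to|Q|^{4/3}Q$ in $C^1_{\rm loc}$. Fix such an
$\epsilon>0$ and choose $\beta$ so that $\min M'=0$. Equation \eqref{gs} is
now analytic on the Banach algebra $H^2_{\rm rad}$, so $M$ is analytic and
the zeros of $M'$ have finite order. Take for $\I$ a small interval around
one of them, and cut off the nonlinearity above the heights of the branch.
\end{proof}

\begin{lemma}
\label{l.tune}
On a regular branch with $S'>0$, let $\omega_1<\dots<\omega_n$ and
$0<\bar s<S(\omega_1)$. There is $\varphi\in C_c^\infty((\bar s,S(\omega_n)))$
such that $\partial_tM'(\omega_i)>0$ at $t=0$ for all $i$.
\end{lemma}
\begin{proof}
Let ${\rm Vol}(\omega,s)$ be the volume of $\{Q_\omega^2>s\}$. The integral
in \eqref{var} equals $\int\varphi(s){\rm Vol}(\omega,s)ds$. Near
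$s=S(\omega)$, the function ${\rm Vol}$ is $(S(\omega)-s)_+^{3/2}$ times a
smooth positive function. Since $S'\ne0$, we have
$\partial_\omega^2{\rm Vol}(\omega_i,s)>0$ for $s$ slightly below
$S(\omega_i)$. A bump function supported there has a nonzero effect on
$M'(\omega_i)$, and none on $M'(\omega_j)$ for $j<i$. The resulting matrix is
triangular and invertible, so a combination of these bumps works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.1}]
Take $g_0$ and $\I$ from Lemma~\ref{l.start}. By Remark~\ref{r.pers} there
are $k_0,\epsilon_0$ such that the branch and \eqref{open} persist when
$\norma{g-g_0}_{C^{k_0}}\le\epsilon_0$, and $m(g):=\min_\I M'$ is continuous
on this ball. For such $g$, the function $M'$ has finitely many zeros.

We construct nonlinearities $g_j$, an increasing sequence $s_j$, frequencies
$\omega_j$ and breathers $\psi_j$ such that
\begin{itemize}
\item[(a)] $m(g_j)=0$, and $S(\omega)>s_j$ at every zero $\omega$ of $M'$;
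\item[(b)] $g_{j+1}=g_j$ on $[0,s_j]$, and
$\norma{g_{j+1}-g_j}_{C^{k_0+j}}\le2^{-j-2}\epsilon_0$;
\item[(c)] $\psi_j$ is a breather for $g_{j+1}$ with $|\psi_j|^2<s_{j+1}$,
and $\psi_j(0)$ is within $2^{-j}$ in $H^1$ of the ground state
$Q_{\omega_j}$ of $g_j$, at which $M'<2^{-j}$.
\end{itemize}
Start with $s_0=0$, and suppose $g_j,s_j$ are given. Let $\omega_c$ be the
smallest zero of $M'$. It fulfills (H3), with $M'>0$ on its left. By
Proposition~\ref{p.fold}, choose $\omega_j<\omega_c$ at which (R1), (R2) hold
with $N=N(k_0+j)$, and such that $S(\omega_j)>s_j$ and
$M'(\omega_j)<2^{-j}$. Choose $s_{j+1}$ strictly between $S(\omega_j)$ and
$S(\omega_c)$.

Apply Lemma~\ref{l.tune} to the zeros of $M'$, with $\bar s=s_{j+1}$. Then
$m(g_j+t\varphi)$ has the sign of $t$ for small $t$. Fix a small $t_0>0$, and
let $g_{j,a}$ and $\psi_j$ be given by Theorem~\ref{t.br} at $Q_{\omega_j}$.
For small $a$ the numbers $m(g_{j,a}\pm t_0\varphi)$ have opposite signs. So
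there is $|t|<t_0$ such that $g_{j+1}:=g_{j,a}+t\varphi$ has $m(g_{j+1})=0$.
Since $|\psi_j|^2<s_{j+1}$ for small $a$, the term $t\varphi$ does not affect
$\psi_j$. If $t_0$ and then $a$ are small enough, (b) and (c) hold, and the
new zeros of $M'$ are close to the old ones, which gives (a).

By (b), $g_j$ converges in $C^\infty$ to a compactly supported $g$, which
fulfills \eqref{open} and $m(g)=0$. So $M'\ge0$ has finitely many zeros, all
interior, and $M$ is strictly increasing. Statement (1) follows from
\cite{Wei86,GSS87} where $M'>0$, and from Lemma~\ref{l.orb} where $M'=0$.

We have $g=g_{j+1}$ on $[0,s_{j+1}]$, so every $\psi_j$ is a breather for
$g$. Along a subsequence $\omega_j\to\omega_\infty$. By (c) and
Remark~\ref{r.pers}, $M'(\omega_\infty)=0$ and
$\psi_j(0)\to Q_{\omega_\infty}$ in $H^1$. Statement (2) follows from
Remark~\ref{r.not}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l.par}}\label{a.par}

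In this appendix $u$, $\rho$ and $W$ are regarded as functions of
$(\theta,y)$, $y=r^2$. For $s_*-4a\le s\le\rho(\theta,0)$ define
$Y=Y(\theta,s)$ by $\rho(\theta,Y)=s$. Then $0\le Y\lesssim a$ and
$Y_\theta=\beta(\theta,Y)$, where $\beta:=-\rho_\theta/\rho_y=O(a)$.

\emph{The kernel.} Put $J:=m+1$, $t:=r/\sqrt Y$ and
$$
w_h(\theta,r):=\int_{s<\rho(\theta,r^2)}K(\theta,r,s)\gamma_h(s)\,ds\ ,\qquad
K:=\sum_{j=0}^JY^{j+1/2}k_j(\theta,Y,t)\ .
$$
In the domain of integration $0\le t\le1$. At fixed $s$ the chain rule gives
$$
\Le\big(Y^{j+1/2}k_j\big)=Y^{j-1/2}{\mathcal D}_jk_j+Y^{j+1/2}{\mathcal R}k_j\ ,
$$
where
$$
{\mathcal D}_j:=-\partial_t^2-\frac{\im\lambda\beta}2(1+2j-t\partial_t)\ ,\qquad
{\mathcal R}:=-\im\lambda(\partial_\theta+\beta\partial_Y)+\omega-W(\theta,t^2Y)\ .
$$
We define the $k_j$ by linear ordinary differential equations in $t$:
\begin{align*}
&{\mathcal D}_0k_0=0\ ,&&k_0|_{t=1}=0\ ,\quad
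\partial_tk_0|_{t=1}=-\frac u{2\rho_y}(\theta,Y)\ ,\\
&{\mathcal D}_jk_j=-{\mathcal R}k_{j-1}\ ,&&
k_j|_{t=1}=\partial_tk_j|_{t=1}=0\qquad(j\ge1)\ .
\end{align*}
They are smooth and reversible on $\T\times[0,y_0]\times[0,1]$. By induction
on $j$, their $C^i$ norms are $\lesssim\Lambda^{c(i+j)}$ with $c$ absolute,
and $\lesssim1$ if $i+j\le20$. Since ${\mathcal R}$ contains no
$\partial_t$, the function $k_j$ vanishes to order $2j+1$ at $t=1$.

The kernel $K$ vanishes at the endpoint $s=\rho$, where $t=1$ and $Y=r^2$. So
the only boundary term in $\Le w_h$ comes from $-\partial_r^2$. It equals
$$
-2r\rho_y\,\partial_tk_0|_{t=1}\,\gamma_h(\rho)=r\gamma_h(\rho)u\ .
$$
Thus the first equation of \eqref{par.0} holds with
$$
\E h:=\int_{s<\rho}Y^{J+1/2}({\mathcal R}k_J)\,\gamma_h(s)\,ds\ .
$$
Both $w_h$ and $\E h$ are supported in $r\lesssim\sqrt a$. A
$\theta$-derivative at fixed $(r,s)$ lowers the power of $Y$, and the order of
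vanishing at $t=1$, by at most one. So $m$ derivatives of $\E h$ produce no
boundary term, and leave a factor $Y^{3/2}\lesssim a^{3/2}$. By
Lemma~\ref{l.gamma}, $\int|\gamma_h|ds\lesssim a^{-1/2}|h|_5$. After
enlarging $c$ we obtain
$$
[w_h]_0+a^{-1}[\E h]_m\lesssim\Lambda^{cm}|h|_5\ ,
$$
where the factor $\Lambda^{cm}$ can be omitted if $m=5$.

\emph{The boundary value.} Put $s=\rho(\theta,0)-\alpha z$, $0\le z\le3$. Then
\begin{equation}
\label{T}
\Tc h:=-w_h(\cdot,0)=\frac1{\Gamma(3/2)}\int_0^3z^{1/2}A(\theta,z)\,
\tilde\gamma_h(\sigma_0(\theta)-z)\,dz\ ,
\end{equation}
with
$$
A:=-c_*\Gamma(3/2)\Big(\frac Y{\alpha z}\Big)^{1/2}\sum_{j=0}^JY^jk_j(\theta,Y,0)\ .
$$
The quotient $Y/(\alpha z)$ is the inverse of
$\int_0^1|\rho_y(\theta,tY)|dt$, so it is smooth and equal to
$b_*^{-1}+O(a)$. Also $k_0(\theta,Y,0)=-Q(0)/(2b_*)+O(a)$. By the choice of
$c_*$, for $m=5$ we have $A=1+O(a)$ in $C^{11}$.

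Expand $A=\sum_{l\le m}A_l(\theta)z^l+z^{m+1}A_{m+1}(\theta,z)$. The
coefficient $A_l$ involves only $k_0,\dots,k_l$, and its $C^i$ norm is
$\lesssim\Lambda^{c(l+i)}$. In particular $A_0$ is independent of $m$ and is
as required in Lemma~\ref{l.reg}. By \eqref{abel},
$$
\Tc h=A_0h+\sum_{l=1}^m\frac{\Gamma(l+3/2)}{\Gamma(3/2)}A_lh_l+\Tc_1h\ ,\qquad
h_l:=(I^lF_h)\circ\sigma_0\ .
$$
The remainder $\Tc_1h$ is the integral of $\tilde\gamma_h(\sigma)$ against a
constant multiple of
$(\sigma_0-\sigma)_+^{m+3/2}A_{m+1}(\theta,\sigma_0-\sigma)$. This kernel is
$C^m$ in $\theta$, so $|\Tc_1h|_m\lesssim\Lambda_1^m|h|_5$.

With $h_0=h$ one has $\partial_\theta h_l=\sigma_0'h_{l-1}$. By induction on
$l$,
$$
|h_l|_j\lesssim\Lambda^{cj}|h|_5+\sum_{i\le j-l}\Lambda^{c(j-i)}|h|_i\ .
$$
Hence for $1\le l\le m$ and $j\le m$
$$
|A_lh_l|_j\lesssim\Lambda^{2cm}|h|_5+\sum_{i\le j-l}\Lambda^{c(l+j-i)}|h|_i\ .
$$
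In the last sum $i<j$ and $l\le j-i$, so \eqref{par.m} follows if $c_0$ is
large enough. Finally, $\Tc h-h$ is given by \eqref{T} with $A-1$ in place of
$A$. For $m=5$ the same estimates hold without powers of $\Lambda$ and with a
factor $a$. This proves \eqref{par.5}.\qed

\section{The saturable nonlinearity}\label{a.sat}

\begin{lemma}
The function $g(s)=s/(1+s)$ fulfills (H1)--(H3).
\end{lemma}
\begin{proof}
Let $0<\omega<1$, and put $T(v):=\norma{\nabla v}_{L^2}^2$ and
$U(v):=\int(G(v^2)-\omega v^2)dx$. By \cite{BL83} there is a ground state $Q$
which minimizes the dilation invariant quotient $T^3/U$ on $\{U>0\}$.

For uniqueness we use the theorem of Serrin and Tang \cite{ST00}. It states
that $\Delta Q+f(Q)=0$ has at most one radial ground state in $\R^3$ if, for
some $b>0$, one has $f\le0$ on $(0,b]$, and $f>0$ with $vf'(v)/f(v)$
nonincreasing on $(b,\infty)$. It applies to $f(v)=(g(v^2)-\omega)v$ because
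\begin{equation}
\label{mono}
\frac{g(s)-\omega}{sg'(s)}=(1-\omega)s+1-2\omega-\frac\omega s
\end{equation}
is strictly increasing.

By the minimizing property $L_+$ has at most one negative eigenvalue. It has
one, since $\partial_jQ$ is in its kernel and changes sign. A radial element
of the kernel would therefore change sign exactly once, at some $r_0$. It
would be orthogonal to
\begin{equation}
\label{ids}
L_+Q=-2g'(Q^2)Q^3\qquad\text{and}\qquad L_+(rQ')=2(g(Q^2)-\omega)Q\ .
\end{equation}
By \eqref{mono} a combination of these two functions changes sign exactly at
$r_0$, which is a contradiction. So (H2) holds. By uniqueness and the
implicit function theorem, the ground states form an analytic branch on
$(0,1)$.

The Pohozaev identity reads $T(Q)=3U(Q)$. So $T(Q)=3\A_\omega(Q)$ increases
with $\omega$. From $G(s)\le s$ we get $T\le3(1-\omega)M$, hence
$M\to\infty$ as $\omega\to1$. From $G(s)\le s^2/2$ and the
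Gagliardo--Nirenberg inequality we get $TM\ge c>0$. Testing the quotient on
$\sqrt\omega\,v(\sqrt\omega\,x)$, where $v\in C_c^\infty$ and
$\int(v^4/2-v^2)>0$, gives $T(Q)=O(\sqrt\omega)$. Hence $M\to\infty$ also as
$\omega\to0$. So $M$ has an interior minimum $\omega_c$. By analyticity it is
a zero of finite order of $M'$, with $M'>0$ on its right.

It remains to show that $\zeta(0)\ne0$. Let $p_+$ be the first component of
the Jost solution at $\nu=0$. By (H2) and Sturm's theorem it changes sign
exactly once, at some $r_0>0$. The function $r^2Q'$ vanishes to second order
at the origin, so \eqref{ids} gives
$\int_0^\infty p_+(g(Q^2)-\omega)rQ\,dr=0$. If $\zeta(0)=0$, then also
$\int_0^\infty p_+rQ\,dr=0$ by \eqref{jost}. Thus
$$
\int_0^\infty p_+\big(g(Q^2)-g(Q(r_0)^2)\big)rQ\,dr=0\ .
$$
This is impossible: $g$ is strictly increasing, so the integrand has a fixed
sign.
\end{proof}

\end{document}
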